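\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{sitch}[theorem]{Situation}
\newcommand{\cO}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\Db}{\mathrm D^b_{\mathrm{Coh}}}
\newcommand{\RHom}{R\mathcal{H}om}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
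\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title[Equidimensional fibrations in any characteristic]{A flatness and semi-orthogonal decomposition theorem for weighted fibrations in any characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a proper equidimensional morphism from a regular scheme to a normal one is flat, with regular target, as soon as its generic fibre carries a complex of Euler characteristic one. This holds over every field and in mixed characteristic, and it extends to weighted (stacky) fibrations. We deduce semi-orthogonal decompositions of Orlov type without assuming flatness or any description of the fibres. The proof rests on the Cohen--Macaulayness of absolute integral closures.
\end{abstract}
\maketitle

\section{Introduction}
Orlov's formulae \cite{Orlov} decompose the derived categories of projective bundles and of blowups, and Li \cite{Li} has extended them to weighted projective stacks and weighted blowups. These are the simplest contractions of the minimal model program, and all the others are expected to behave in the same way. In particular, a conjecture recorded by Kawatani and Okawa \cite[Conjecture 1.1]{KO} predicts that a smooth projective variety whose canonical class is not nef has a nontrivial semi-orthogonal decomposition.

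The first obstacle is the base of the contraction. Suppose $f:X\to Z$ is proper, $X$ is regular and $Rf_*\cO_X=\cO_Z$. Then $Lf^*$ is fully faithful, but it preserves $\Db$ only if $Z$ is regular. For a (weighted) projective bundle this is automatic, because $f$ is flat by construction. For a general contraction one has no local model, and miracle flatness is of no help, since regularity of $Z$ is among its hypotheses. Our first result replaces that hypothesis with a numerical condition on the generic fibre.

By a \emph{weighted fibration} we mean a proper morphism $f:X=[U/\Gm]\to Z$, where $\Gm$ acts with finite stabilisers. This includes all proper morphisms of schemes. We call $f$ \emph{equidimensional} if, for each $n\geq1$, every component of the fixed locus $U^{\mu_n}$ dominates $Z$ with fibres of constant dimension; for an integral scheme $X$ this is the usual notion. The \emph{index} of $f$ is the greatest common divisor of the Euler characteristics of the coherent sheaves on its generic fibre. We prove:

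\begin{theorem}\label{thm-main}
Let $Z$ be a normal, integral, excellent scheme. Assume that $Z$ is of finite type over a field, or that the residue fields of its closed points are perfect of positive characteristic. Let $f:X\to Z$ be an equidimensional weighted fibration with $X$ regular. If $f$ has index one, then $Z$ is regular and $f$ is flat.
\end{theorem}

The second alternative covers all schemes of finite type over $\Z$. The index is one if the generic fibre has $\chi(\cO)=1$, or a zero-cycle of degree one, or an exceptional object. No positivity, vanishing or separability is assumed. As $X$ need not be connected, the theorem also says that $Z$ is regular if it has two regular finite covers of coprime degrees.

\begin{example}
The hypotheses on $f$ are all needed. Work over $\mathbb C$ and let $Z=\A^2/\mu_n$, with $\mu_n$ acting by scalars and $n\geq2$. If $\mu_n$ acts freely on an elliptic curve $C$ by translations, then $(C\times\A^2)/\mu_n\to Z$ is equidimensional with smooth source, but has index $n$. The minimal resolution of $Z$ has index one, but a fibre jumps. Finally $[\A^2/\mu_n]\to Z$ has index one and no jumping fibre, but its stacky locus does not dominate $Z$.
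\end{example}

With Theorem \ref{thm-main} in hand, both of Orlov's embeddings extend to arbitrary fibres:

\begin{theorem}\label{thm-sod}
Let $Z$ be as in Theorem \ref{thm-main} and let $f:X\to Z$ be an equidimensional weighted fibration with $X$ regular. Let $r\geq1$.
\begin{enumerate}[label=\normalfont(\roman*)]
\item Let $\E_1,\dots,\E_r\in\Db(X)$ satisfy $Rf_*\RHom(\E_a,\E_a)=\cO_Z$ for all $a$, and $Rf_*\RHom(\E_b,\E_a)=0$ for $b>a$. Then the functors $\Phi_a=Lf^*(-)\otimes^L\E_a$ embed $\Db(Z)$ in $\Db(X)$, and there is a semi-orthogonal decomposition
\[\Db(X)=\langle\mathsf C,\im\Phi_1,\dots,\im\Phi_r\rangle.\]
\item Let $j:X\hookrightarrow Y$ be an effective Cartier divisor on a noetherian algebraic stack, with normal bundle $\mathcal L$. Suppose $Rf_*\cO_X=\cO_Z$ and $Rf_*\mathcal L^a=0$ for $1\leq a\leq r$. Then the functors $\Psi_a=j_*(Lf^*(-)\otimes\mathcal L^a)$ embed $\Db(Z)$ in $\Db(Y)$, and there is a semi-orthogonal decomposition
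\[\Db(Y)=\langle\mathsf C,\im\Psi_r,\dots,\im\Psi_1\rangle.\]
\end{enumerate}
In each case $\mathsf C$ is the right orthogonal of the other components.
\end{theorem}

For the exceptional divisor of a weighted blowup with regular centre and weights $d_0,\dots,d_n$, one takes $r=\sum d_i-1$ in (ii) and finds the exceptional components of \cite[Theorem 1.1]{Li}. For extremal contractions we obtain:

\begin{corollary}\label{cor-KO}
Let $\pi$ be the contraction of a $K$-negative extremal ray of a smooth complex projective variety $Y$, and let $X\subseteq Y$ be the locus covered by the contracted curves. Suppose $X$ is smooth of codimension at most one and the fibres of $X\to\pi(X)$ have constant dimension. Then $\Db(Y)$ has a nontrivial semi-orthogonal decomposition.
\end{corollary}

This falls short of the Kawatani--Okawa conjecture. We do not treat small contractions, jumping fibres or singular exceptional divisors.

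The proof of Theorem \ref{thm-main} takes place over a complete local ring $R$ of residue characteristic $p>0$. Slicing $X$ produces a regular finite extension $A$ of $R$, of degree $\delta$ say. Given an $R$-module $N$ of finite length, we form its \emph{underived} pullbacks to $X$ and to $A$. Both are perfect complexes, and we show that they become isomorphic on a common finite cover. This yields the formula
\[\chi\big(X,(N\otimes_R\cO_X)\otimes^L\E\big)=\frac{\ell(N\otimes_RA)}{\delta}\,\chi(X_\eta,\E_\eta).\]
If the index is one, the fraction is therefore an integer for every $N$. We then show that this forces $A$ to be free over $R$.

\subsection{Related Results}
Over $\mathbb C$, the smoothness of the base of an equidimensional extremal contraction of a smooth variety is a conjecture of Andreatta and Wi\'sniewski; see \cite{AW}. It is a special case of Theorem \ref{thm-main}. The classical cases are one-dimensional fibres \cite{Ando}, linear fibres \cite{Fujita} and two-dimensional bases \cite{ABW}. In positive characteristic, extremal contractions of smooth threefolds were classified by Koll\'ar \cite{Kollar}. Wu and Zhang \cite{WZ} prove the Kawatani--Okawa conjecture in dimensions three and four, using the classification of contractions.

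For complex varieties, Theorem \ref{thm-main} is also predicted by Gurjar's conjecture that normal finite images of smooth germs are quotient singularities, as the local fundamental group would then act freely on a cover of the fibre. That reasoning breaks down in characteristic $p$, where the singularity $xy=z^p$ is a finite image of a smooth germ and has trivial local fundamental group. I am not aware of an earlier result of this generality in positive or mixed characteristic.

The one deep input is the theorem of Hochster--Huneke \cite{HH} and Bhatt \cite{Bhatt} on absolute integral closures. Such rings are used to detect regularity by Bhatt, Iyengar and Ma in \cite{BIM}. In characteristic $p$ the number $\ell(A/IA)/\delta$ is the Hilbert--Kunz multiplicity of the ideal $I$, and the idea of counting direct summands comes from the theory of the $F$-signature \cite{SV,HL}. The module used to count them in Lemma \ref{lemma-integrality} is a standard construction with coherent functors \cite{Auslander}. Our index is the one studied by Esnault, Levine and Wittenberg \cite{ELW}. The passage to weighted fibrations follows Thomason's localisation argument \cite{Th92}. Once $Z$ is known to be regular, the proof of Theorem \ref{thm-sod} is the usual one, as in \cite{Orlov,BS,Li}.

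\section{Preliminaries}
We fix our terminology and state the results that will be quoted. Throughout, $T=\Gm$.

\subsection{Weighted Fibrations}
Let $Z$ be an integral excellent scheme with generic point $\eta$. Excellent schemes are understood to be noetherian.

\begin{definition}
A regular scheme $U$, separated and of finite type over $Z$, is \emph{equidimensional} over $Z$ if each connected component $U'$ dominates $Z$ and satisfies $\dim U'_z\leq\dim U'_\eta$ for all $z\in Z$. The empty scheme is allowed.
\end{definition}

For a point $x\in U'$ over $z$, the dimension formula then gives
\begin{equation}\label{eqn-dim}
\dim\cO_{U,x}=\dim\cO_{Z,z}+\dim U'_\eta-\operatorname{trdeg}_{k(z)}k(x)\geq\dim\cO_{Z,z}.
\end{equation}

\begin{lemma}[{\cite[\S3]{Th92}}]\label{lemma-fixed}
Let $T$ act over $Z$ on a regular scheme $U$ which is separated and of finite type over $Z$. Then $U^{\mu_n}$ is a regular, $T$-invariant, closed subscheme, and the trivial character of $\mu_n$ does not occur in its conormal bundle.
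\end{lemma}

\begin{definition}
A \emph{weighted fibration} is a proper morphism $f:X=[U/T]\to Z$, where $U$ is a nonempty separated $Z$-scheme of finite type on which $T$ acts over $Z$ with finite stabilisers. If $X$ is regular, $f$ is \emph{equidimensional} if $U^{\mu_n}$ is equidimensional over $Z$ for every $n\geq1$. The \emph{index} of $f$ is the greatest common divisor of the numbers
\[\chi(X_\eta,\E_\eta)=\sum(-1)^i\dim_{k(\eta)}H^i(X_\eta,\E_\eta),\qquad \E\in\Db(X).\]
\end{definition}

Every coherent sheaf on $X_\eta$ extends to $X$, so this agrees with the definition in the introduction. Note that $U^{\mu_1}=U$, and that $U^{\mu_n}$ is empty for large $n$. The functor $Rf_*$ preserves $\Db$: coherence is \cite[Theorem 1.2]{Olsson}, and boundedness holds because taking $T$-invariants is exact.

\begin{example}
A proper $Z$-scheme $X$ is a weighted fibration, with $U=X\times T$. So is the stacky $\Proj$ of a finitely generated, non-negatively graded algebra with $\cO_Z$ in degree zero. For a weighted projective stack over a regular base, the fixed loci give smaller weighted projective stacks, so the fibration is equidimensional.
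\end{example}

\subsection{Grothendieck Groups}
Let $V$ be a separated scheme of finite type over an algebraically closed field. We write $G(V)$ for the Grothendieck group of coherent sheaves, tensored with $\Q$. If $T$ acts on $V$, we write $G^T(V)$ for the equivariant version, which is a module over the representation ring $\Q[t^{\pm1}]$. Both satisfy d\'evissage, localisation and homotopy invariance \cite{Th87}. We filter both by the dimension of supports.

\begin{lemma}\label{lemma-filtration}
Suppose $T$ acts on $V$ with finite stabilisers. Then $\operatorname{gr}G^T(V)$ is generated over $\Q[t^{\pm1}]$ by the classes $[\cO_B]$ of invariant integral closed subschemes. If $B$ has generic stabiliser $\mu_m$, then in $\operatorname{gr}G^T(V)$ we have
\[t^m[\cO_B]=[\cO_B],\qquad[\mathcal V]\cdot[\cO_B]=(t^{w_1}+\dots+t^{w_s})[\cO_B]\]
for any equivariant vector bundle $\mathcal V$ with $\mu_m$-weights $w_1,\dots,w_s$ along $B$. In particular, $G^T(V)$ is killed by a power of $\prod(t^m-1)$, where $m$ runs over the orders of the stabilisers.
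\end{lemma}
\begin{proof}
By the generic slice theorem for torus actions, $B$ has a dense invariant open subset of the form $(T/\mu_m)\times B'$. After shrinking $B'$, a given equivariant coherent sheaf on this subset is a sum of twists of the structure sheaf by characters, and these characters matter only modulo $m$. Now use d\'evissage and the localisation sequence.
\end{proof}

\subsection{Absolute Integral Closures}
If $U$ is an integral scheme, we write $\nu:U^+\to U$ for its normalisation in an algebraic closure of its function field, and similarly for domains. This construction commutes with localisation.

\begin{theorem}[{\cite{HH}, \cite[Theorem 5.1]{Bhatt}}]\label{thm-CM}
Let $(S,\mathfrak n)$ be an excellent normal local domain whose residue field has positive characteristic. Then $H^i_{\mathfrak n}(S^+)=0$ for all $i<\dim S$.
\end{theorem}

If $U$ is excellent, $U^+$ is the limit of the normalisations of $U$ in finite extensions, and these are finite over $U$. We will use the following fact to return to a finite level.

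\begin{lemma}[{\cite[Proposition 3.20]{TT}}]\label{lemma-limit}
Let $(Y_i)$ be a cofiltered system of quasi-compact quasi-separated schemes with affine transition maps. If two perfect complexes on some $Y_i$ become isomorphic on $\lim Y_i$, then they become isomorphic on some $Y_j$.
\end{lemma}

\section{Some Euler characteristic computations}
In this section we prove the formula announced in the introduction. We work in the following setting.

\begin{sitch}\label{sitch}
Let $(R,\m,k)$ be a complete noetherian normal local domain of dimension $c$, with $k$ algebraically closed of characteristic $p>0$. Let $R\subseteq A$ be a finite extension with $A$ a regular local ring, and put $\delta=\rk_RA$. Write $\ell$ for length, which is the same over $R$ and over $A$, and $\chi$ for the alternating sum of the lengths of cohomology modules.
\end{sitch}

\begin{proposition}\label{prop-euler}
In Situation \ref{sitch}, let $X\to\Spec R$ be an equidimensional weighted fibration with $X$ regular. For every $R$-module $N$ of finite length and every $\E\in\Db(X)$, we have
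\[\delta\cdot\chi\big(X,(N\otimes_R\cO_X)\otimes^L\E\big)=\ell(N\otimes_RA)\cdot\chi(X_\eta,\E_\eta).\]
\end{proposition}

We stress that the tensor products over $R$ are not derived. The derived ones need not be bounded.

\begin{lemma}\label{lemma-acyclic}
Let $U$ be regular, connected and equidimensional over $R$, and let $g:U^+\to\Spec A$ be an $R$-morphism. The following perfect complexes on $U^+$ have cohomology only in degree zero:
\begin{enumerate}[label=\normalfont(\roman*)]
\item $L\nu^*\G$, for a coherent sheaf $\G$ on $U$ supported on the closed fibre $U_k$;
\item $Lg^*M$, for an $A$-module $M$ of finite length.
\end{enumerate}
Consequently, for every $R$-module $N$ of finite length,
\begin{equation}\label{eqn-compare}
L\nu^*(N\otimes_R\cO_U)\cong N\otimes_R\cO_{U^+}\cong Lg^*(N\otimes_RA).
\end{equation}
\end{lemma}
\begin{proof}
Let $P$ be the pushforward of either complex along the affine morphism $\nu$. Its stalks vanish outside $U_k$. Let $x\in U_k$, and put $(S,\mathfrak n)=\cO_{U,x}$ and $e=\dim S$. The stalk $P_x$ is represented by a complex of finite free $S^+$-modules in degrees $[-e,0]$. In case (i) this is because $S$ is regular. In case (ii) it is because $A$ is regular of dimension $c$, and $c\leq e$ by \eqref{eqn-dim}. Theorem \ref{thm-CM} now shows that $R\Gamma_{\mathfrak n}(P_x)$ has no cohomology in negative degrees.

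Suppose some stalk $P_x$ has cohomology in negative degrees, and choose such an $x$ with $e$ minimal. Let $H^{-i}(P_x)$ be the lowest nonzero cohomology module. By minimality it is supported at $\mathfrak n$, so
\[H^{-i}(R\Gamma_{\mathfrak n}P_x)=\Gamma_{\mathfrak n}H^{-i}(P_x)=H^{-i}(P_x)\neq0.\]
This is a contradiction, which proves (i) and (ii). Each outer term of \eqref{eqn-compare} is thus isomorphic to its zeroth cohomology sheaf, which is the middle term.
\end{proof}

A morphism $g$ as in the lemma always exists. Indeed, $A$ embeds over $R$ in the function field of $U^+$, and its image is integral over $R$.

\begin{lemma}\label{lemma-tor}
Let $i:W\hookrightarrow U$ be a closed immersion of regular schemes, both equidimensional over $R$. Then $Li^*(N\otimes_R\cO_U)=N\otimes_R\cO_W$ for every $R$-module $N$ of finite length.
\end{lemma}
\begin{proof}
We may assume $U$ and $W$ are connected. Choosing a point of $U^+$ over the generic point of $W$ gives a morphism $i^+:W^+\to U^+$ over $i$. Put $C=Li^*(N\otimes_R\cO_U)$. This is a bounded complex with coherent cohomology supported on $W_k$. By \eqref{eqn-compare} for $U$, we have
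\[L\nu_W^*C\cong L(g\circ i^+)^*(N\otimes_RA),\]
which lies in degree zero by Lemma \ref{lemma-acyclic}(ii) for $W$. On the other hand, Lemma \ref{lemma-acyclic}(i) for $W$ gives $H^j(L\nu_W^*C)=\nu_W^*H^j(C)$. Since $\nu_W$ is surjective, Nakayama's lemma shows that $H^j(C)=0$ for $j\neq0$.
\end{proof}

Fix a system of parameters of $R$. Let $\q$ be the ideal it generates and $K$ its Koszul complex. By Serre's formula for multiplicities \cite[Chapter IV]{Serre}, there is an integer $e(\q)>0$ such that
\begin{equation}\label{eqn-serre}
\chi(K\otimes_RC)=e(\q)\sum(-1)^i\rk_RH^i(C)\qquad\text{for all }C\in\Db(R).
\end{equation}
As $A$ is regular, $K\otimes_RA$ is a resolution of $A/\q A$. Hence $\ell(A/\q A)=e(\q)\delta$.

Fix also an $R$-module $N$ of finite length. By d\'evissage, a bounded coherent complex on $U$ supported on $U_k$ has a class in $G(U_k)$. We set
\[\alpha_U=\ell(A/\q A)\,[N\otimes_R\cO_U]-\ell(N\otimes_RA)\,[K\otimes_R\cO_U]\in G(U_k).\]
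If $T$ acts on $U$ over $R$, the same expression defines a class $\alpha_U^T\in G^T(U_k)$.

\begin{lemma}\label{lemma-schemes}
If $U$ is regular and equidimensional over $R$, then $\alpha_U=0$.
\end{lemma}
\begin{proof}
We may assume $U$ is connected. By \eqref{eqn-compare} and Lemma \ref{lemma-limit}, there are an integral scheme $U'$, a finite surjection $h:U'\to U$ and an $R$-morphism $g:U'\to\Spec A$ such that
\[Lh^*(N\otimes_R\cO_U)\cong Lg^*(N\otimes_RA).\]
We also have $Lh^*(K\otimes_R\cO_U)\cong Lg^*(A/\q A)$. For an $A$-module $M$ of finite length, a composition series shows that $[h_*Lg^*M]=\ell(M)[h_*Lg^*k]$ in $G(U_k)$. Applying $h_*$ and the projection formula, we find
\[[h_*\cO_{U'}]\cdot\alpha_U=0.\]
Here $h_*\cO_{U'}$ is a perfect complex, because $U$ is regular, and it acts on $G(U_k)$ by the derived tensor product. It has rank $\deg h$ at every point. Comparing lengths at the generic points of supports shows that it acts on $\operatorname{gr}G(U_k)$ as multiplication by $\deg h$. It therefore acts injectively on $G(U_k)$.
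\end{proof}

\begin{lemma}\label{lemma-equivariant}
Let $T$ act over $R$ with finite stabilisers on a regular scheme $U$, and suppose $U^{\mu_n}$ is equidimensional over $R$ for all $n\geq1$. Then $\alpha_U^T=0$.
\end{lemma}
\begin{proof}
Let $\p_n\subseteq\Q[t^{\pm1}]$ be the prime ideal of the primitive $n$th roots of unity, so that $t^w-1\in\p_n$ exactly when $n$ divides $w$. By Lemma \ref{lemma-filtration}, $G^T(U_k)$ is supported at finitely many of the $\p_n$. It suffices to fix $n$ and show that $\alpha^T_U$ vanishes after localising at $\p_n$. Let $i:W=U^{\mu_n}\hookrightarrow U$ be the inclusion.

We first show that $\alpha_W^T$ vanishes at $\p_n$. The torus $T'=T/\mu_n$ acts on $W$, and its representation ring is $\Q[t^{\pm n}]$. For $s\geq1$, let $T'$ act on $\A^s$ with weight one and put
\[W_s=\big(W\times(\A^s\setminus0)\big)/T'.\]
This is a Zariski-locally trivial bundle over $\mathbb P^{s-1}_R$ with fibre $W$, so it is a regular scheme, equidimensional over $R$. Homotopy invariance and localisation give
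\[G((W_s)_k)=G^{T'}(W_k)/(t^n-1)^s,\]
and $\alpha^{T'}_W$ maps to $\alpha_{W_s}$, which is zero by Lemma \ref{lemma-schemes}. Thus $\alpha_W^{T'}$ is divisible by every power of $t^n-1$, and hence so is its image $\alpha_W^T$. Since $G^T(W_k)_{\p_n}$ is killed by a power of $\p_n$, the class $\alpha_W^T$ vanishes there.

By Lemma \ref{lemma-tor} we have $Li^*\alpha_U^T=\alpha_W^T$. It remains to see that $Li^*$ is injective after localising at $\p_n$. No stabiliser on $U_k\setminus W_k$ has order divisible by $n$, so $G^T(U_k\setminus W_k)_{\p_n}=0$ by Lemma \ref{lemma-filtration}. Hence $i_*$ is surjective at $\p_n$, and we need only show that $Li^*i_*$ is injective there.

This operator is multiplication by $\lambda=\sum(-1)^j[\wedge^j\mathcal N^\vee]$, where $\mathcal N^\vee$ is the conormal bundle of $W$. By Lemmas \ref{lemma-fixed} and \ref{lemma-filtration}, $\lambda$ multiplies each generator $[\cO_B]$ of $\operatorname{gr}G^T(W_k)$ by a product $\prod(1-t^{w})$ in which no $w$ is divisible by $n$. Such a product is a unit at $\p_n$. So every element of $\operatorname{gr}G^T(W_k)_{\p_n}$ is killed by an operator $\prod(\lambda-u_j)$ in which the $u_j$ are units. It follows that $\lambda$ is injective on the graded module, and hence on $G^T(W_k)_{\p_n}$.
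\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-euler}]
Write $X=[U/T]$. Since $\E$ is perfect and $X$ is proper, $\G\mapsto\chi(X,\G\otimes^L\E)$ is a linear form on $G^T(U_k)$. By \eqref{eqn-serre}, applied to $R\Gamma(X,\E)$, its value on $[K\otimes_R\cO_U]$ is $e(\q)\chi(X_\eta,\E_\eta)$. Evaluate this form on $\alpha_U^T=0$ and divide by $e(\q)$.
\end{proof}

\section{Local Case}
We now prove Theorem \ref{thm-main} over a complete local ring. Let $(R,\m,k)$ be as in Situation \ref{sitch}. We first produce the ring $A$.

\begin{lemma}\label{lemma-slice}
Suppose $U$ is regular and equidimensional over $R$, and $U_k\neq\emptyset$. Then $R$ has a finite extension which is a regular local ring.
\end{lemma}
\begin{proof}
Let $x$ be a closed point of $U_k$, and let $d$ be the dimension of the generic fibre of the component through $x$. Then $S=\cO_{U,x}$ has dimension $c+d$ by \eqref{eqn-dim}, while $\dim S/\m S\leq d$. By prime avoidance, we can choose successively $y_1,\dots,y_d$, forming part of a regular system of parameters of $S$, such that $S/(\m,y_1,\dots,y_d)$ has finite length. The ring $A=\hat S/(y_1,\dots,y_d)$ is regular of dimension $c$, and it is finite over $R$ because $R$ is complete. Since $R$ is a domain of the same dimension, $R\to A$ is injective.
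\end{proof}

\begin{lemma}\label{lemma-integrality}
In Situation \ref{sitch}, suppose $\delta$ divides $\ell(N\otimes_RA)$ for every $R$-module $N$ of finite length. Then $A$ is free over $R$, and $R$ is regular.
\end{lemma}
\begin{proof}
By the Krull--Schmidt theorem, write $A=\bigoplus M_i^{\oplus a_i}$ as an $R$-module, with the $M_i$ indecomposable and pairwise non-isomorphic. Each $M_i$ is torsion-free, so it has positive rank. Put $\Lambda=\End_R(A)$. As $k$ is algebraically closed, the quotient of $\Lambda$ by its radical is $\prod\mathrm{Mat}_{a_i}(k)$. Choose a maximal proper $\Lambda$-submodule $J\subseteq A$. Then $A/J$ is a simple $\Lambda$-module, so after renumbering we have $\ell(A/J)=a_1$.

We claim that $\delta$ divides $a_1$. Let $v\in A^{\oplus s}$ be a tuple of generators of the $R$-module $J$. Since $J$ is stable under $\Lambda$,
\[J=\{\varphi(v):\varphi\in\Hom_R(A^{\oplus s},A)\}.\]
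Choose a presentation $F_1\xrightarrow{\partial}F_0\to A^{\oplus s}\to0$ by finite free $R$-modules, and a lift $\tilde v\in F_0$ of $v$. Define
\[N=\coker\big(F_0^\vee\to F_1^\vee\oplus R,\quad\varphi\mapsto(\varphi\circ\partial,\varphi(\tilde v))\big),\]
and let $u\in N$ be the class of $(0,1)$. Then $N\otimes_RA$ is the cokernel of
\[\Hom_R(F_0,A)\to\Hom_R(F_1,A)\oplus A.\]
So for $w\in A$, we have $u\otimes w=0$ if and only if $w=\varphi(\tilde v)$ for some $\varphi:F_0\to A$ with $\varphi\circ\partial=0$, that is, if and only if $w\in J$. Thus $u\otimes A$ is a copy of $A/J$ inside $N\otimes_RA$.

This submodule has finite length, so by Krull's intersection theorem it meets $\m^b(N\otimes_RA)$ trivially for large $b$. With $N'=N/\m^bN$, we obtain an exact sequence
\[0\to A/J\to N'\otimes_RA\to(N'/Ru)\otimes_RA\to0.\]
Both $N'$ and $N'/Ru$ have finite length, and the claim follows.

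Since $\delta=\sum a_i\rk M_i$, the claim forces $A\cong M_1^{\oplus\delta}$ with $M_1$ of rank one. As $R$ is normal we have $\End_R(M_1)=R$, and hence
\[R^{\oplus\delta}\cong\Hom_R(M_1,A)=\Hom_A(M_1\otimes_RA,A).\]
The right-hand side is a reflexive $A$-module of rank one. It is therefore isomorphic to $A$, because $A$ is factorial. So $A$ is free over $R$, and regularity descends along the faithfully flat map $R\to A$.
\end{proof}

\begin{proposition}\label{prop-local}
Let $R$ be a complete noetherian normal local domain whose residue field is algebraically closed of positive characteristic. If there is an equidimensional weighted fibration $X\to\Spec R$ of index one with $X$ regular, then $R$ is regular.
\end{proposition}
\begin{proof}
The closed fibre is nonempty by properness, so Lemma \ref{lemma-slice} puts us in Situation \ref{sitch}. Taking sums and shifts, we find $\E\in\Db(X)$ with $\chi(X_\eta,\E_\eta)=1$. By Proposition \ref{prop-euler}, $\delta$ divides $\ell(N\otimes_RA)$ for every $N$ of finite length. Now apply Lemma \ref{lemma-integrality}.
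\end{proof}

\section{Reduction to the Local Case}
\begin{proof}[Proof of Theorem \ref{thm-main}]
Write $X=[U/T]$, and fix $\E\in\Db(X)$ with $\chi(X_\eta,\E_\eta)=1$.

Suppose first that the closed points of $Z$ have perfect residue fields of positive characteristic. Let $z$ be a closed point, and let $R$ be the completion of the strict henselisation of $\cO_{Z,z}$. By excellence, $\Spec R\to Z$ is a regular morphism. Hence $R$ is a normal local domain with algebraically closed residue field, and $U_R$ is regular.

We check that $X_R$ is equidimensional. Fixed loci commute with base change, so consider a component $W$ of some $U^{\mu_n}$. By flatness, the generic points of $W_R$ are the minimal primes of $k(W)\otimes_{\cO_{Z,z}}R$. This ring is flat over $R$, so they lie over the generic point of $\Spec R$. The generic fibre of $W_R$ has pure dimension $\dim W_\eta$, and no fibre has larger dimension, as required.

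The pullback of $\E$ shows that $X_R$ has index one. By Proposition \ref{prop-local}, $R$ is regular, and so is $\cO_{Z,z}$. Since $z$ was an arbitrary closed point, $Z$ is regular. Then $U\to Z$ is flat by \eqref{eqn-dim} and miracle flatness, and so $f$ is flat.

Now suppose $Z$ is of finite type over a field $F$. The data $(Z,U,\E)$, together with the action, descend to data $(Z_0,U_0,\E_0)$ over a finitely generated subfield $F_0$. These satisfy the same hypotheses, by faithfully flat descent. Spread them out to $(Z_S,U_S,\E_S)$, flat over a finitely generated subring $S\subseteq F_0$ with fraction field $F_0$, so that $[U_S/T]\to Z_S$ is a weighted fibration.

The following closed subsets miss the generic fibre over $S$:
\begin{itemize}
\item the non-normal locus of $Z_S$ and the non-regular locus of $U_S$;
\item the components of the $U_S^{\mu_n}$ which do not dominate $Z_S$;
\item the loci in the other components where the fibre dimension over $Z_S$ jumps.
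\end{itemize}
Only finitely many of these are nonempty, and their images in $\Spec S$ are constructible. After inverting an element of $S$, they are all empty. The closed points of $Z_S$ have finite residue fields, so $U_S\to Z_S$ is flat by the first case. By base change $U\to Z$ is flat. It is also surjective and $U$ is regular, so $Z$ is regular.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-sod}]
In case (i) the complex $\RHom(\E_1,\E_1)$ has Euler characteristic one on the generic fibre, and in case (ii) the sheaf $\cO_X$ does. So $Z$ is regular by Theorem \ref{thm-main}. Every object of $\Db(Z)$ is therefore perfect, and the functors $\Phi_a$ and $\Psi_a$ preserve $\Db$. So do their right adjoints
\[\Phi_a^R=Rf_*\RHom(\E_a,-),\qquad\Psi_a^R=Rf_*\big(Lj^*(-)\otimes\mathcal L^{1-a}\big)[-1].\]
It remains to check full faithfulness and semi-orthogonality.

For (i), the projection formula gives
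\[\Phi_b^R\Phi_a(\F)=\F\otimes^LRf_*\RHom(\E_b,\E_a).\]
So the unit is an isomorphism when $a=b$, and the composite vanishes when $b>a$.

For (ii), we use the triangle $\G\to j^!j_*\G\to\G\otimes\mathcal L[-1]$ of a Cartier divisor. It yields a triangle
\[\F\otimes^LRf_*\mathcal L^{b-a}\to\Psi_a^R\Psi_b(\F)\to\F\otimes^LRf_*\mathcal L^{b-a+1}[-1].\]
If $a=b$, the third term vanishes and the first map is the unit. If $1\leq a<b\leq r$, both outer terms vanish.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-KO}]
Let $f:X\to Z$ be the first map in the Stein factorisation of $\pi|_X$. Then $Z$ is a normal projective variety, and $f$ is equidimensional with fibres of positive dimension.

If $X=Y$, then $-K_X$ is $f$-ample, so $Rf_*\cO_X=\cO_Z$ by relative Kodaira vanishing \cite{KM}. We apply Theorem \ref{thm-sod}(i) with $\E_1=\cO_X$.

Otherwise $X$ is the exceptional divisor of $\pi$, and its normal bundle $\mathcal L$ is $f$-antiample by the negativity lemma \cite{KM}. By adjunction, $\omega_X^{-1}$ and $\mathcal L\otimes\omega_X^{-1}=\omega_Y^{-1}|_X$ are both $f$-ample. Hence $\cO_X$ and $\mathcal L$ have no higher direct images. Moreover $f_*\mathcal L=0$, since this sheaf is torsion-free and $\mathcal L$ has no sections on a general fibre. We apply Theorem \ref{thm-sod}(ii) with $r=1$.

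In both cases $\Db(Z)$ is a nonzero semi-orthogonal component of $\Db(Y)$. The support of each of its objects is a union of fibres of $f$, so it contains no skyscraper sheaf, and the decomposition is nontrivial.
\end{proof}

\end{document}
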